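\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cD}{\mathcal D}
\newcommand{\tO}{\widetilde O}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Tracy--Widom law for addition of matrices conjugated by a random permutation}
\author{Claude}
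\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $A+UBU^*$, where $A$ is diagonal, $B$ is a deterministic Hermitian matrix, and $U$ is a uniform random permutation matrix instead of a Haar unitary. Under explicit incoherence conditions on $B$, we prove that the eigenvalues at a regular edge of the free additive convolution converge to the Airy point process. In particular, the extreme eigenvalue has Tracy--Widom fluctuations. The theorem contains edge universality for the Haar model and shows that it persists when the Haar matrix is frozen or replaced by the Fourier matrix, provided the diagonal entries are shuffled. It also gives the Tracy--Widom law for random subframes of real equiangular tight frames, for instance for random principal submatrices of Paley conference matrices. The proof exposes the permutation one site at a time at a real energy just outside the spectrum, and then derives the edge loop equations from random transpositions.
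\end{abstract}

\maketitle

\section{Introduction}

By Voiculescu's theorem \cite{Voi}, the eigenvalue distribution of $A+UBU^*$, with $U$ Haar unitary, is asymptotically the free additive convolution $\mu_A\boxplus\mu_B$. The local theory of this model is well developed. Bao, Erd\H os and Schnelli proved optimal local laws in the bulk \cite{BES1,BES2} and at regular, i.e.\ square-root, edges \cite{BES3}, where they predicted Tracy--Widom fluctuations. Bulk universality is due to Che and Landon \cite{CL}. The prediction at the edge was confirmed by Ji and Park \cite{JP}; see also \cite{Ahn}. All these works use the invariance of the model under a continuous group of dimension of order $N^2$.

On the global scale much less randomness is needed. Free convolution also arises when the two eigenbases are related by a fixed Fourier or Hadamard matrix and only diagonal entries, signs or orderings are random \cite{TCSV,AF}. Haikin, Zamir and Gavish \cite{HZG} observed numerically that random subframes of deterministic tight frames have spectra that closely match those of the corresponding Haar model, the Jacobi ensemble. The limiting density was established in \cite{MMP,Kun}, and the behavior of the largest eigenvalue was raised as a problem in \cite[Section 1.4]{Kun}. This leads to the question whether the universal fluctuations of the free sum really need Haar randomness.

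In this paper we show that at a regular edge they do not. We replace the unitary group by the symmetric group. Thus $B$ is completely deterministic, and the only randomness is the order of the diagonal entries of $A$. These entries need no regularity and may take just two values. If the resolvent of $B$ has small and evenly spread entries, then the smallest eigenvalues converge jointly to the Airy$_\beta$ process, with the centering and scale dictated by $\mu_A\boxplus\mu_B$. The result of \cite{JP} follows by conditioning on the Haar matrix. For random subframes of real equiangular tight frames we obtain the Tracy--Widom law with the same constants as Johnstone \cite{Joh} found for the Jacobi ensemble.

There are two difficulties. First, the rows of $B$ carry no randomness, so the large deviation bounds that start the usual proofs of local laws are unavailable. Instead, we expose the permutation one site at a time and follow the Green function at one \emph{real} energy, at distance $N^{-2/3+2\eps}$ from the edge. This process has one unstable direction, and the leading noise in that direction cancels because the entries of $A$ are sampled without replacement. Second, there is no Gaussian component to work with. We identify the limit through the loop equation criterion of Bourgade and Huang \cite{BH}. The loop equations come from an exact trace identity and a Wick rule for the diagonal Green function entries.

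Several ingredients have precedents. The factorization in Lemma \ref{lem:alg} goes back to Haagerup \cite{Haa} and Lehner \cite{Leh}. The exposure process is a discrete relative of the method of characteristics \cite{vSW,AH}. Its analysis borrows from randomized Gaussian elimination \cite{KS} and from the barrier method \cite{BSS}. Microscopic loop equations were used for edge universality of random regular graphs in \cite{HMY}, and combined with eigenvector information in the bulk in \cite{HHW,GHW}. Our tightness argument follows the moment method of \cite{BMP}.

Section \ref{s:main} states the results and Section \ref{s:det} contains the deterministic input. The proof is outlined in Section \ref{s:outline} and carried out in Sections \ref{s:flow}--\ref{s:loop}. The applications are proved in Section \ref{s:appl}.

{\it Notation:} Constants $c,C>0$ do not depend on $N$. We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ for $a\lesssim b\lesssim a$. The normalized trace is $\tr$ and the usual trace is $\Tr$. We use $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_p$ for the $\ell^p$ norm of a vector, and $\|\cdot\|_{\rm HS}$ for the Hilbert--Schmidt norm. The entrywise product of matrices is $X\circ Y$, and $\Pi$ is the orthogonal projection onto the constant vectors. An event holds with high probability if its complement has probability $O(N^{-D})$ for every $D$. We write $X\prec Y$, or $X=O_\prec(Y)$, if for every $\delta>0$ we have $|X|\le N^\delta Y$ with high probability, uniformly in all parameters.

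\section{The model and the main results}\label{s:main}

\subsection{Model and assumptions}
Let $A=\diag(a_1,\dots,a_N)$ be real and let $B$ be Hermitian. Both are deterministic, with empirical eigenvalue distributions $\mu_A$ and $\mu_B$. Let $U$ be a uniformly distributed $N\times N$ permutation matrix, and set
\[
H=A+UBU^*,\qquad G(z)=(H-z)^{-1}.
\]
The eigenvalues of $H$ are $\lambda_1\le\dots\le\lambda_N$. We treat the lower edge; the upper edge follows by a change of sign. Fix constants $C_0>0$ and $0<\fc\le1/6$.

\begin{assumption}[Regular edge]\label{a:edge}
We have $\|A\|,\|B\|\le C_0$. There are $\omega_A,\omega_B\in[-C_0,C_0]$ with $A-\omega_B\ge2\fc$ and $B-\omega_A\ge2\fc$ such that $g=(A-\omega_B)^{-1}$ and $R=(B-\omega_A)^{-1}$ satisfy
\begin{equation}\label{eq:edge}
\tr g=\tr R=:m,\qquad \Big(\frac{\tr g^2}{m^2}-1\Big)\Big(\frac{\tr R^2}{m^2}-1\Big)=1 .
\end{equation}
\end{assumption}

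These are the subordination equation and the edge equation, and
\[
E_-:=\omega_A+\omega_B+1/m
\]
is the lower edge of $\mu_A\boxplus\mu_B$; see Lemma \ref{lem:det}. Under the hypotheses of \cite{BES3}, the limiting measures have these properties by \cite[Section 3.1]{BES3}. The matrices $A$ and $B$ then inherit them for large $N$, because the product in \eqref{eq:edge} crosses $1$ transversally; see \eqref{eq:thetaprime}. We define
\begin{equation}\label{eq:xy}
\nu=\Big(\frac{\tr g^2}{m^2}-1\Big)^{1/2},\qquad x=\frac1\nu\Big(\frac gm-1\Big),\qquad y=\nu\Big(\frac Rm-1\Big),
\end{equation}
so that $\tr x=\tr y=0$ and $\tr x^2=\tr y^2=1$. The scale $\varsigma$ of the edge fluctuations is given by
\begin{equation}\label{eq:scale}
\kappa_1=\frac{\tr g^2}{m\nu},\qquad \kappa_2=\tr x^3+\tr y^3,\qquad \varsigma=\frac{\kappa_2^{1/3}}{\kappa_1}N^{-2/3}.
\end{equation}

The next assumption replaces general relative position. Let $R^\circ(\omega)=(B-\omega)^{-1}-\tr(B-\omega)^{-1}$.

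\begin{assumption}[Incoherence]\label{a:inc}
The following hold for all complex $\omega,\omega'$ within distance $\fc$ of $\omega_A$.
\begin{itemize}
\item[$(i)$] $\max_{i,j}|R^\circ(\omega)_{ij}|\le N^{-1/3-\fc}$.
\item[$(ii)$] For $X=R^\circ(\omega)$ and $Y\in\{R^\circ(\omega'),R^\circ(\omega')^T\}$ we have $\|X\circ Y-\tr(XY^T)\Pi\|\le N^{-\fc}$.
\item[$(iii)$] Either $B$ is real, and we set $\beta=1$; or $N^{-1}\sum_{i,j}|\im B_{ij}|^2\ge\fc$, and we set $\beta=2$.
\end{itemize}
\end{assumption}

The value of $\beta$ does not depend on $N$. Condition $(ii)$ is a mixing condition. It excludes, for example, a $B$ with two diagonal blocks of equal size, for which $H$ would be a direct sum.

\subsection{Main results}
Let $\mathfrak a_1^{(\beta)}>\mathfrak a_2^{(\beta)}>\cdots$ be the Airy$_\beta$ point process, i.e.\ the edge scaling limit of the GOE for $\beta=1$ and of the GUE for $\beta=2$. Its top point has the Tracy--Widom distribution $\mathrm{TW}_\beta$.

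\begin{thm}[Edge universality]\label{thm:main}
Under Assumptions \ref{a:edge} and \ref{a:inc}, for every fixed $k$,
\begin{equation}\label{eq:main}
\Big(\frac{E_--\lambda_1}{\varsigma},\dots,\frac{E_--\lambda_k}{\varsigma}\Big)\longrightarrow\big(\mathfrak a_1^{(\beta)},\dots,\mathfrak a_k^{(\beta)}\big)
\end{equation}
in distribution as $N\to\infty$.
\end{thm}

The proof also gives high probability bounds. Fix any constant $\eta_0>0$ and any deterministic sequence $1\le M_N\prec1$, and put
\[
\cD=\{E_--\varsigma w:\ |w|\le M_N,\ |\im w|\ge\eta_0\}.
\]

\begin{thm}[Green function at the edge]\label{thm:green}
Under the same assumptions, for every $\delta>0$ we have $\lambda_1\ge E_--N^{-2/3+\delta}$ with high probability. Moreover, uniformly in $z\in\cD$,
\[
\max_{i,j}\Big|G_{ij}(z)-\frac{\delta_{ij}}{a_i-\omega_B}\Big|\prec N^{-1/3}.
\]
\end{thm}

We give two applications. Note that Assumption \ref{a:edge} involves only the spectra of $A$ and $B$.

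\begin{cor}[Haar and Fourier conjugation]\label{cor:haar}
Let the real diagonal matrices $A$ and $B_0$ satisfy Assumption \ref{a:edge}, and let $B=VB_0V^*$. Here $V$ is independent of $U$ and is
\begin{itemize}
\item[$(a)$] Haar orthogonal $(\beta=1)$ or Haar unitary $(\beta=2)$; or
\item[$(b)$] the unitary discrete Fourier matrix with uniformly permuted columns $(\beta=2)$.
\end{itemize}
Then \eqref{eq:main} holds conditionally on $V$, for almost every sequence $V=V_N$.
\end{cor}

In case $(a)$ the matrix $UV$ is again Haar distributed, so averaging over $V$ recovers the theorem of Ji and Park.

Up to a scalar, the Gram matrix of an equiangular tight frame of $N$ vectors in $\mathbb R^{qN}$ is a real orthogonal projection $Q$ with $Q_{ii}=q$ and $Q_{ij}^2=q(1-q)/(N-1)$ for $i\ne j$. Subframes correspond to principal submatrices. An example is $Q=\frac12(1+\mathsf C/\sqrt{N-1})$, with $\mathsf C$ a symmetric Paley conference matrix.

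\begin{cor}[Random subframes]\label{cor:etf}
Let $Q$ be any such projection. Let $\ell_1\ge\ell_2\ge\cdots$ be the eigenvalues of a uniformly chosen principal submatrix of size $pN$. Assume $p,q\ge c$ and $p+q\le1-c$, and write $p=\sin^2\mathsf a$, $q=\sin^2\mathsf b$ with $\mathsf a,\mathsf b\in(0,\pi/2)$. Then, for every fixed $k$, in distribution,
\[
\Big(\frac{4N^2\sin2\mathsf a\,\sin2\mathsf b}{\sin^4(2\mathsf a+2\mathsf b)}\Big)^{1/3}\big(\ell_j-\sin^2(\mathsf a+\mathsf b)\big)_{j\le k}\longrightarrow\big(\mathfrak a_j^{(1)}\big)_{j\le k}.
\]
\end{cor}

The smallest eigenvalues, for $c\le p\le q-c$ and $q\le1-c$, are covered by applying the corollary to $1-Q$.

\begin{rem}
If the $a_i$ are independent and identically distributed, Theorem \ref{thm:main} applies conditionally on $\mu_A$ whenever the assumptions hold. The centering $E_-$ is then random. We expect that the exponent $1/3$ in Assumption \ref{a:inc} cannot be lowered without changing the centering, and that $(ii)$ can be relaxed to a spectral gap condition. We prove neither statement, and we do not treat the bulk.
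\end{rem}

From now on we conjugate $H$ by $U^*$. Thus $H=A+B$, where $B$ is deterministic and the diagonal of $A$ is in uniformly random order. The matrices $g$ and $x$ are permuted along with $A$, while $R$, $y$ and all traces in \eqref{eq:edge}--\eqref{eq:scale} remain deterministic.

\section{Subordination and factorization at the regular edge}\label{s:det}

\begin{lem}\label{lem:alg}
Let $g,R$ be any invertible matrices, let $m,\nu>0$, and put $x=(g/m-1)/\nu$ and $y=\nu(R/m-1)$. Then
\begin{equation}\label{eq:fact}
g^{-1}+R^{-1}-1/m=m\,g^{-1}(1-xy)R^{-1}.
\end{equation}
If this matrix has an inverse $G$, then, with $\Gamma=y(1-xy)^{-1}$,
\begin{equation}\label{eq:GGamma}
(1-xy)^{-1}=mR^{-1}Gg^{-1},\qquad G=g+\frac{g\Gamma g}{m\nu}.
\end{equation}
\end{lem}

\begin{proof}
Multiplied by $g$ on the left and $R$ on the right, both sides of \eqref{eq:fact} equal $R+g-gR/m$. Hence $G=(1+y/\nu)(1-xy)^{-1}g$. Now use $(1-xy)^{-1}=1+x\Gamma$ and $x+1/\nu=g/(m\nu)$.
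\end{proof}

For the data of Assumption \ref{a:edge}, the left side of \eqref{eq:fact} is $H-E_-$. We also need this factorization slightly below the edge. For $0<\eps\le\fc/10$ set
\[
\Psi=N^{-1/3},\qquad \alpha=N^{\eps}\Psi,\qquad \psi=(N\alpha)^{-1/2}=N^{-\eps/2}\Psi .
\]

\begin{lem}\label{lem:det}
We have $m,\nu,\kappa_1,\kappa_2\sim1$ and $E_-=\inf\operatorname{supp}\mu_A\boxplus\mu_B$. There are real numbers $\wh\omega_A=\omega_A+O(\alpha)$ and $\wh\omega_B=\omega_B+O(\alpha)$ with the following properties. The matrices $\wh g=(A-\wh\omega_B)^{-1}$ and $\wh R=(B-\wh\omega_A)^{-1}$ have the same normalized trace $\wh m$. If $\wh\nu,\wh x,\wh y$ are defined from them by \eqref{eq:xy}, and $\wh E=\wh\omega_A+\wh\omega_B+1/\wh m$, then
\[
\tr\wh x=\tr\wh y=0,\qquad \tr\wh x^2=1,\qquad \tr\wh y^2=\frac1{1+\alpha},\qquad 0<E_--\wh E\sim\alpha^2 .
\]
\end{lem}

\begin{proof}
Both factors in \eqref{eq:edge} are bounded above, hence also below. So $m,\nu,\kappa_1\sim1$. For $0<u\le m+c$, choose $\omega_B(u)$ and $\omega_A(u)$ below the spectra of $A$ and $B$ so that the corresponding resolvents $g_u,R_u$ have normalized trace $u$. Let $\Theta(u)$ be the corresponding product in \eqref{eq:edge}, and let $E(u)=\omega_A(u)+\omega_B(u)+1/u$. Since $\omega_B'=1/\tr g_u^2$ and $\omega_A'=1/\tr R_u^2$,
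\[
E'(u)=\frac{u^2(1-\Theta(u))}{\tr g_u^2\,\tr R_u^2},\qquad
\frac{\mathrm d}{\mathrm du}\frac{\tr g_u^2}{u^2}=\frac{2\big(\tr g_u^3\tr g_u-(\tr g_u^2)^2\big)}{u^3\tr g_u^2}.
\]
The last numerator equals $N^{-2}\sum_{i,j}g_ig_j(g_i-g_j)^2$, where $g_i$ are the eigenvalues of $g_u$. It is positive, and of order one at $u=m$. The same holds for $R_u$. Thus $\Theta$ is increasing and $\Theta'(m)\sim1$. Inserting $g=m(1+\nu x)$ and $R=m(1+y/\nu)$ gives
\begin{equation}\label{eq:thetaprime}
\Theta'(m)=\frac{2(1+\nu\tr x^3-\nu^2)+2(\nu^2+\nu\tr y^3-1)}{m(1+\nu^2)}=\frac{2\kappa_2}{\kappa_1},
\end{equation}
so $\kappa_2$ is positive and of order one. All derivatives are bounded near $m$. Choosing $\wh m$ with $\Theta(\wh m)=1/(1+\alpha)$ therefore gives the hatted quantities.

Finally, by additivity of the $R$-transform, $E(\cdot)$ inverts the Stieltjes transform of $\mu_A\boxplus\mu_B$ near $-\infty$. As $E'>0$ on $(0,m)$ and $E'(m)=0$, this transform continues analytically along $(-\infty,E_-)$ but not through $E_-$.
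\end{proof}

A product of boundedly many resolvents of $B$, at points within $\fc/2$ of $\omega_A$, is a divided difference of $(B-\omega)^{-1}$. By Cauchy's formula, Assumption \ref{a:inc} $(i)$--$(ii)$ therefore holds, up to constants, for the traceless parts of such products and of their linear combinations with bounded coefficients. We use this without further comment.

For $z$ near $E_-$ we keep $y$ fixed and move $x$. Put $g(z)=(A-\omega_B-z+E_-)^{-1}$ and $x(z)=(g(z)/m-1)/\nu$. Then $H-z=g(z)^{-1}+R^{-1}-1/m$, and Lemma \ref{lem:alg} applies. The derivative $\dot x:=x'(E_-)=g^2/(m\nu)$ satisfies $\tr\dot x=\kappa_1$. Our basic objects are
\begin{equation}\label{eq:GammaF}
\Gamma^F(z)=F(1-x(z)y)^{-1}=F+Fx(z)\Gamma(z),\qquad \Gamma=\Gamma^y,\qquad F\in\{y,\wt y\},\quad \wt y:=y^2-1 .
\end{equation}
By \eqref{eq:GGamma}, $\|\Gamma^F(z)\|\lesssim|\im z|^{-1}$. Since $\Gamma=y+\Gamma x(z)y$ and $y\Gamma=\Gamma^{\wt y}+1+x(z)\Gamma$, taking the trace of the first relation gives the exact identity
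\begin{equation}\label{eq:star}
\tr x(z)+\tr\big((x(z)^2-1)\Gamma(z)\big)+\tr\big(x(z)\Gamma^{\wt y}(z)\big)=0 .
\end{equation}

\section{Outline of the proof}\label{s:outline}

In Section \ref{s:flow} we work at the energy $\wh E$. We start from the zero matrix in place of $\wh x$ and fill in its diagonal one random site at a time. Suppose that a fraction $\rho$ of the sites is still unexposed, and let $T$ be the restriction of the current $\Gamma$ to these sites. We show that the entries of $T$ stay of size $\psi$, that its rows have squared norm close to $\rho/(\rho+\alpha)$, and that $\|T\|$ grows essentially like $1/\rho$. The relative errors are of order $\psi/\rho$, which is small until $\rho$ is somewhat below $\alpha$. The sites remaining at that point are too few to matter. The unstable quantity is $\tr T$ plus the mean of the unused entries of $\wh x$. Each of these two terms fluctuates too much, but their leading fluctuations cancel.

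In Section \ref{s:green} we pass from $\wh E$ to $z\in\cD$ by a resolvent identity. It shows that $\Gamma(z)-\Gamma(\wh E)$ is small as a Schur multiplier, which is stronger than an entrywise bound.

In Sections \ref{s:wick} and \ref{s:loop} we turn \eqref{eq:star} into the loop equations. The weights $x^2-1$ and $x$ in \eqref{eq:star} are centered, so we can integrate by parts using transpositions. This produces the empirical covariance of the diagonal entries of $\Gamma^F$ and $\Gamma$. The Schur multiplier bound allows us to show that this covariance is the one predicted by Gaussian eigenvectors. The last two terms of \eqref{eq:star} then yield the same expression, with coefficients $\tr x^3$ and $\tr y^3$. This explains the constant $\kappa_2$.

\section{Sequential exposure of the permutation}\label{s:flow}

\begin{pro}\label{pro:flow}
Let $F$ and $W$ be deterministic matrices of norm $O(1)$, and let the entries of $F$ be $O(\psi)$. Then $H-\wh E>0$ with high probability, and, with $\wh\Gamma=\wh y(1-\wh x\wh y)^{-1}$,
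\[
\max_{i,j}\big|\big(F(1-\wh x\wh y)^{-1}\big)_{ij}\big|\prec\psi,\qquad \|W\circ(\wh\Gamma-\wh y)\|\prec\psi .
\]
\end{pro}

Only hatted quantities occur in this section, so \emph{we drop the hats}. The entries of $y$ and of $y^2-\tr y^2$ are $O(\psi)$.

\subsection{The process}
At stage $n=N,N-1,\dots,0$ there is a set $I$ of $n$ unexposed sites and a pool of $n$ unused diagonal entries of $x$. To pass to stage $n-1$, choose $k\in I$ and a member $\xi$ of the pool, uniformly and independently, and place $\xi$ at site $k$. At stage $0$ the entries are in uniformly random order.

Let $x^{(n)}$ be the diagonal matrix of the entries placed so far, with zeros on $I$. Set $\Gamma=y(1-x^{(n)}y)^{-1}$, which is Hermitian, and $\Gamma^F=F(1-x^{(n)}y)^{-1}$. A prime denotes the value at the next stage. Then
\begin{equation}\label{eq:step}
(\Gamma^F)'_{ij}=\Gamma^F_{ij}+t\,\Gamma^F_{ik}\Gamma_{kj},\qquad t=\frac{\xi}{1-\xi\Gamma_{kk}},
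\end{equation}
and likewise for $\Gamma$. Let $\chi_1,\chi_2$ be the first two empirical moments of the pool, and put
\[
\rho=\frac nN,\qquad \theta=\theta_n=\frac{\rho}{\rho+\alpha},\qquad T=(\Gamma_{ij})_{i,j\in I},\qquad S=T\circ\overline T,\qquad Z=S-\theta\Pi ,
\]
where $\Pi$ acts on $\mathbb C^I$. Note that $\theta_N=\tr y^2$.

A \emph{row} is the restriction to $I$ of any of the $N$ rows of $\Gamma$ or of $\Gamma^F$. We write $r^i=(\Gamma_{ij})_{j\in I}$. Every row $r$ evolves by $r'=(r+tr_kT_{k\cdot})|_{I\setminus\{k\}}$. For two rows $r,s$, with values $r_{(N)},s_{(N)}$ at stage $N$, let
\[
D_{rs}=rs^*-(\theta_n/\theta_N)\,r_{(N)}s_{(N)}^* .
\]

Let $L=N^\delta$ with $0<\delta\le\eps/100$, and let $n_*=\lceil L^{-4}N\alpha\rceil$. For $n\ge n_*$,
\begin{equation}\label{eq:small}
n^{-1/2}\le L^2\psi,\qquad \theta\ge L^{-4}/2,\qquad L^{20}\psi/\rho\le N^{-5\eps/4}.
\end{equation}
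We stop the process at the first stage at which one of the following conditions fails, for some indices or rows. Condition (a) is imposed at all stages, the others only for $n\ge n_*$.
\begin{align*}
&\text{(a)}\ \ |\Gamma_{ij}|,|\Gamma^F_{ij}|\le L\psi,\quad |\chi_1|+|\chi_2-1|\le Ln^{-1/2};
&&\text{(b)}\ \ |D_{rs}|\le L^{10}\psi/\rho;\\
&\text{(c)}\ \ |r^iT(r^i)^*|\le L^5/\rho;
&&\text{(d)}\ \ \|T\|\le L^6/\rho;\\
&\text{(e)}\ \ \|Z\|\le N^{-\eps};
&&\text{(f)}\ \ \|r\|_4^4\le L\psi^2 .
\end{align*}
All conditions hold at $n=N$. We will improve each bound by a power of $N$, with high probability, at every stage reached, \emph{including the stage at which the process stops}. It follows that with high probability no condition ever fails. The pool is a uniform sample, so Hoeffding's inequality already gives $|\chi_1|+|\chi_2-1|\prec n^{-1/2}$.

We record what holds before stopping. By (a), $t=O(1)$ and $1-\xi\Gamma_{kk}\ge1/2$. Let $g^{(n)}=m(1+\nu x^{(n)})>0$ and consider the Hermitian matrix $(g^{(n)})^{-1}+R^{-1}-1/m$. It equals $R^{-1}>0$ at stage $N$ and $H-E$ at stage $0$. Each step changes it by rank at most one. By \eqref{eq:fact}, the step multiplies its determinant by $(1-\xi\Gamma_{kk})/(1+\nu\xi)>0$. By interlacing, it stays positive definite. By \eqref{eq:GGamma}, the $I\times I$ block of its inverse is $m(1+T/\nu)$. Hence
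\begin{equation}\label{eq:lower}
T\ge-\nu .
\end{equation}

Let $\E_n$ be the conditional expectation given stage $n$, and let $\phi_k=\E_n[t\,|\,k]$. Always $\phi_k=\chi_1+O(L\psi)$. For $n\ge n_*$, conditions (a), (b) and \eqref{eq:small} give
\begin{gather}
\phi_k=\chi_1+T_{kk}+O(L^4\psi^2)=O(L^3\psi),\qquad \E_n[t^2\,|\,k]=1+O(L^3\psi),\label{eq:tmom}\\
rs^*=O(\theta),\qquad (r^iT)_k=r^i(r^k)^*=\theta\delta_{ik}+O(L^{10}\psi/\rho).\label{eq:gram}
\end{gather}
In particular, all rows have norm $O(1)$, and $S$ has row sums $(T^2)_{kk}=\theta+O(L^{10}\psi/\rho)$.

For a scalar or matrix increment $\Delta$ made at stage $n$, we call $n\E_n\Delta$ its \emph{drift}. We say that its \emph{noise} is at most $b$ if $\|\Delta\|\lesssim b$ and $n\|\E_n\Delta\Delta^*\|+n\|\E_n\Delta^*\Delta\|\lesssim b^2$. All our noise bounds $b_n$ are deterministic and nonincreasing in $n$. Lemma \ref{lem:freedman} then gives
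\begin{equation}\label{eq:doob}
\sum_{\ell>n}\Delta_\ell=\sum_{\ell>n}\frac{\text{drift at stage }\ell}{\ell}+O_\prec(b_n).
\end{equation}

\subsection{Rows and operator norms}
In this subsection $n\ge n_*$.

\smallskip\noindent{\bf Step 1: condition (b).}
We have
\[
r'(s')^*-rs^*=t\big(r_k\overline{(sT)_k}+(rT)_k\bar s_k\big)+\big(t^2(T^2)_{kk}-(1+tT_{kk})^2\big)r_k\bar s_k .
\]
Also $n(\theta_{n-1}-\theta_n)=\theta(\theta-1)+O(1/n)$. Hence $D_{rs}$ has noise at most $L^7\psi/\rho$ and drift
\[
(\theta-1)D_{rs}+\sum_{k\in I}r_k\bar s_k\big((T^2)_{kk}-\theta\big)+O(L^9\psi/\rho).
\]
Let $e_n=\max_i|D_{r^ir^i}|$, so that $|(T^2)_{kk}-\theta|\le e_n+O(\psi)$. For $r=s=r^i$, by \eqref{eq:gram} and \eqref{eq:small}, the drift is at most $(1-\theta)e_n+\theta e_n+O(L^9\psi/\rho)$ in modulus. Thus \eqref{eq:doob} and Lemma \ref{lem:gronwall} give $e_n\prec L^9\psi/\rho$. For general $r,s$ the drift is then at most $|D_{rs}|+O_\prec(L^9\psi/\rho)$. The same argument gives $D_{rs}\prec L^9\psi/\rho$.

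\smallskip\noindent{\bf Step 2: condition (c).}
Let $r=r^i$, $v=rT$ and $h_i=rTr^*$. For $k\in I$ we have $h_k=(T^3)_{kk}$. Updating $r$ and $T$, and then deleting the coordinate $k$, gives
\begin{align*}
h_i'-h_i={}&2t\re\big(\bar r_k(rT^2)_k\big)+t|v_k|^2+t^2|r_k|^2h_k+2\big(t^2(T^2)_{kk}-1\big)\re(\bar r_kv_k)\\
&+O\big(|r_k|^2+L\psi|r_k||v_k|\big).
\end{align*}
By \eqref{eq:gram}, $\sum_k|v_k|^4\lesssim1+(L^{10}\psi/\rho)^2\|T\|^2\lesssim\rho^{-2}$. Together with (a), (c), (d) and \eqref{eq:small}, this shows that the noise is at most $1/\rho$. By \eqref{eq:tmom} and \eqref{eq:gram}, the drift is
\[
\sum_{k\in I}|r_k|^2h_k+2(\theta-1)h_i+O(1/\rho),
\]
which is at most $(2-\theta)\max_j|h_j|+O(1/\rho)$ in modulus. Apply Lemma \ref{lem:gronwall} with $\gamma_\ell=1-\theta_\ell$. Since
\[
\sum_{\ell>n}\frac{1-\theta_\ell}{\ell}\le\log\frac{\theta_N}{\theta_n}\le\log(2L^4),
\]
we obtain $\max_j|h_j|\prec L^4/\rho$.

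\smallskip\noindent{\bf Step 3: condition (d).}
Fix an even $p\ge4$, and write $M_a=(T^a)_{kk}$ and $\mu_a=(|T|^a)_{kk}$. The rank one determinant formula and Cramer's rule give
\[
\frac{\det(1-\zeta T')}{\det(1-\zeta T)}=f_0(1-\zeta tf_2)+\zeta tf_1^2=1+\sum_{a\ge1}\zeta^a\big((1+tM_1)M_a-tM_{a+1}\big),
\]
where $f_j=(T^j(1-\zeta T)^{-1})_{kk}$. Taking logarithms and comparing the coefficients of $\zeta^p$, we claim that
\begin{equation}\label{eq:schatten}
\tfrac1p\big(\Tr (T')^p-\Tr T^p\big)=tM_{p+1}+\big(t^2M_2-1+O(L\psi)\big)M_p+O\big((1+\mu_3)(1+\mu_{p-1})\big),
\end{equation}
with constants depending on $p$.

To see this, give a product $\prod_iM_{b_i}$ the weight $\sum_i(b_i-2)_+$. The $j$-th order term of the logarithm contains only products of weight at most $p-j$. Since $M_1,M_2=O(1)$, H\"older's inequality bounds every product of weight at most $p-3$ by $C(1+\mu_{p-1})$. For $j=2$, the products of weight $p-2$ are $M_2M_p$, with coefficient $t^2$; $M_1M_p$; and $M_aM_b$ with $a,b\ge3$ and $a+b=p+2$. The last ones are at most $\mu_3\mu_{p-1}$ by log-convexity. This proves \eqref{eq:schatten}.

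By \eqref{eq:lower} and (c), $\mu_3\le M_3+2\nu M_2\lesssim L^5/\rho$. Using $\theta\le1$, $|\phi_k|\|T\|\le N^{-\eps}$ and Young's inequality, the drift of $\Tr T^p$ is at most
\[
C_pN^{-\eps}\Tr T^p+C_p\frac{L^5}{\rho}\big(n+\Tr|T|^{p-1}\big)\le2\Tr T^p+C_p'N\Big(\frac{L^5}{\rho}\Big)^p .
\]
Hence $\E[\Tr T^p;\ \text{stage $n$ is reached}]\le C_pN^4(L^5/\rho)^p$. As $p$ is arbitrary, $\|T\|\prec L^5/\rho$.

\smallskip\noindent{\bf Step 4: condition (e).}
The matrix $S'$ is the restriction to $I\setminus\{k\}$ of $S+S_{\cdot k}S_{k\cdot}+\Delta$, where
\[
\Delta=t\big(J\,\overline T\,\overline J+\overline J\,TJ\big)+(t^2-1)S_{\cdot k}S_{k\cdot},\qquad J=\diag(T_{ik})_{i\in I}.
\]
We extend these matrices by zero to size $N\times N$. We have $\|J\|\le L\psi$, $\sum_k J\overline J\lesssim1$, $\|S_{\cdot k}\|\lesssim L\psi$ and $\|S\|\lesssim1$. Thus the noise of $\Delta$ is at most $L^7\psi/\rho$. The drift of $tJ\,\overline T\,\overline J$ is $\overline T\circ(T\diag(\phi)T)$, of norm $O(L^9\psi/\rho)$ by Lemma \ref{lem:schur}. The drift of the last term of $\Delta$ has norm $O(L^3\psi)$. Therefore $\|\sum_{\ell>n}\Delta_\ell\|\prec L^9\psi/\rho$.

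The increment $Z_{\cdot k}Z_{k\cdot}$ has drift $Z^2$ and noise at most $L^2\psi$. So the sum of these increments has norm $O_\prec(N^{-2\eps})$.

Let $f$ be a unit vector supported on the current set $I$, with $\sum_if_i=0$. At every earlier stage $S_{k\cdot}f=Z_{k\cdot}f$. Summing the increments, and using Assumption \ref{a:inc} $(ii)$ at stage $N$, we get
\[
\sup_f|f^*Sf|\prec N^{-\fc}+L^9\psi/\rho+N^{-2\eps}.
\]
Moreover, $Z$ is symmetric and its row sums are $O_\prec(L^9\psi/\rho)$ by Step 1. Hence $\|Z\|\prec N^{-5\eps/4}$.

\smallskip\noindent{\bf Step 5: condition (f).}
Let $u=(|r_j|^2)_{j\in I}$ and $v=(\bar r_j|r_j|^2)_{j\in I}$, so that $\|v\|\lesssim L^2\psi^2$. Expanding the fourth power gives
\[
\|r'\|_4^4-\|r\|_4^4\le4t\re\big(r_k(Tv)_k\big)+Cu_k(Su)_k+CL^4\psi^4u_k .
\]
The right side has noise at most $L^9\psi^3/\rho\le\psi^2$. Its first and last terms have drift $O(L^{11}\psi^3/\rho)$. The drift of the middle term is
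\[
Cu^TSu\lesssim\theta/n+\|Z\|\|r\|_4^4\lesssim\psi^2,
\]
because $\theta/n\le(N\alpha)^{-1}=\psi^2$. Hence $\|r\|_4^4\prec\psi^2$.

\subsection{The unstable direction and the entries}

\noindent{\bf Step 6: the unstable direction.}
Let $n\ge n_*$. Put $d=(T_{kk})_{k\in I}$, let $\bar d$ be its mean, and let $\vartheta=\chi_1+\bar d$. Then $\vartheta=0$ at stage $N$, and
\begin{equation}\label{eq:unstable}
(n-1)(\vartheta'-\vartheta)=(\chi_1-\xi)+(\bar d-T_{kk})+t(T^2)_{kk}-tT_{kk}^2=(\theta-1)\xi+O(L^{10}\psi/\rho).
\end{equation}
The factor $\theta-1$ is the cancellation announced in Section \ref{s:outline}. By \eqref{eq:tmom} and \eqref{eq:gram}, the conditional mean of \eqref{eq:unstable} is $\theta\vartheta+O(L^{13}\psi^2/\rho)$. We have $L^{13}\psi\le\alpha$ and
\[
\sum_{\ell>n}\frac{(1-\theta_\ell)^2}{(\ell-1)^2}\le\frac{N\alpha}{n^2}=\Big(\frac{\alpha\psi}{\rho}\Big)^2 .
\]
The error term in \eqref{eq:unstable} adds $O((L^{12}\psi^2/\rho)^2)$ to the quadratic variation. Lemma \ref{lem:freedman} therefore gives
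\[
|\vartheta_n|\le O_\prec(\alpha\psi/\rho)+\sum_{\ell>n}\frac{|\vartheta_\ell|}{\ell-1}.
\]
By Lemma \ref{lem:gronwall}, $\vartheta\prec\alpha\psi/\rho$. Consequently
\begin{equation}\label{eq:thetavar}
\theta\vartheta\prec\psi .
\end{equation}

\smallskip\noindent{\bf Step 7: condition (a).}
By \eqref{eq:step}, an entry of $\Gamma$ or $\Gamma^F$ has increment $tr_k\bar s_k$ for two rows $r,s$. Let $n\ge n_*$. The noise is at most $L^{1/2}\psi$ by (f). The drift is
\begin{equation}\label{eq:entrydrift}
\vartheta\,rs^*+\sum_{k\in I}r_k\bar s_k(d_k-\bar d)+O(L^4\psi^2),
\end{equation}
and $\vartheta\,rs^*\prec\psi$ by \eqref{eq:gram} and \eqref{eq:thetavar}.

For the entry $T_{ii}$, the sum in \eqref{eq:entrydrift} equals $(Z(d-\bar d))_i$. The matrix $Z$ is bounded on $\ell^\infty$. By (e) and Riesz--Thorin interpolation, its norm on $\ell^p$ is $O(N^{-2\eps/p})$ for $p\ge2$. Let $d_*$ be the maximum of $\|d\|_p$ over the stages $n\ge n_*$ that are reached. Then \eqref{eq:doob} gives
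\[
d_*\le N^{1/p}\,O_\prec(L^{1/2}\psi)+CN^{-2\eps/p}(\log N)\,d_* .
\]
As $p$ is arbitrary, $\|d\|_\infty\prec L^{1/2}\psi$. Returning to \eqref{eq:entrydrift}, all entries of $\Gamma$ and $\Gamma^F$ are $O_\prec(L^{1/2}\psi)$ for $n\ge n_*$.

Each of the remaining $n_*$ increments is $O(L^2\psi^2)$. At stage $\ell$ its conditional mean is $O_\prec((\ell^{-1/2}+L\psi)L^2\psi^2)$. By Lemma \ref{lem:freedman}, their partial sums are
\[
O_\prec\big((\sqrt{n_*}+n_*L\psi)L^2\psi^2\big)=O_\prec(\psi).
\]
This improves (a) at all stages.

\begin{proof}[Proof of Proposition \ref{pro:flow}]
By Steps 1--7, with high probability the process reaches stage $0$ and no condition fails. Then $H-E>0$, and the entries of $\Gamma^F$ are at most $L\psi$.

The increment of $W\circ\Gamma$ is $tJW\overline J$, where now $J=\diag(\Gamma_{ik})_{i\le N}$. We have $\|r^i\|=O(1)$ at all stages, since $\|r^i\|^2\le nL^2\psi^2$ for $n<n_*$. So the noise is at most $L\psi$. By Lemma \ref{lem:schur}, the drift has norm at most $\|W\|\max_i\|r^i\|^2\max_k|\phi_k|\lesssim L^3\psi$, in both ranges of $n$. Thus $\|W\circ(\Gamma-y)\|\prec L^3\psi$. Since $\delta$ in $L=N^\delta$ is arbitrarily small, the proposition follows.
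\end{proof}

\section{Green function estimates at the edge}\label{s:green}

We restore the hats and return to the matrices $\Gamma^F(z)$ of \eqref{eq:GammaF}. Let $z_0=\wh E+\ii N^{-10}$. The imaginary part only serves to give a deterministic polynomial bound on $\Gamma^F(z_0)$. For $F\in\{y,\wt y\}$ put
\[
\tau_F=\tr Fy,\qquad \sigma_F=\tr Fy^T .
\]
Then $\tau_y=1$ and $\tau_{\wt y}=\tr y^3$.

\begin{pro}\label{pro:green}
Let $F\in\{y,\wt y\}$. There is a deterministic $\gamma_F=O(\alpha)$ such that, uniformly in $z\in\cD$ and $\zeta\in\cD\cup\{z_0\}$,
\begin{gather}
\Gamma^F_{ij}(z)\prec\Psi,\qquad \Gamma^F_{ij}(z_0)=\gamma_F\delta_{ij}+O_\prec(N^{-\eps/2}\Psi),\label{eq:entries}\\
\sup_{\|W\|\le1}\|W\circ(\Gamma(z)-\Gamma(z_0))\|\prec N^{3\eps}\Psi,\label{eq:multiplier}\\
\|F\circ\Gamma(\zeta)^T-\tau_F\Pi\|+\|F\circ\Gamma(\zeta)-\sigma_F\Pi\|\prec N^{-\fc}.\label{eq:flat}
\end{gather}
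\end{pro}

\begin{proof}
Apply \eqref{eq:GGamma} to the two factorizations of $H-\wh E$, given by $(x(\wh E),y)$ and by $(\wh x,\wh y)$. This yields
\[
\Gamma^F(\wh E)=F_1(1-\wh x\wh y)^{-1}J_1,\qquad \Gamma(\wh E)=J_2\wh\Gamma J_2+J_3,\qquad F_1=\frac m{\wh m}F\big(1+(\wh\omega_A-\omega_A)\wh R\big),
\]
with diagonal matrices $J_1,J_2=1+O(\alpha)$ and $J_3=O(\alpha)$. Put $\gamma_F=\tr F_1=O(\alpha)$. The entries of $F_1-\gamma_F$ are $O(\psi)$. Proposition \ref{pro:flow}, applied to $F_1-\gamma_F$ and to $\wh y$, and the identity $(1-\wh x\wh y)^{-1}=1+\wh x\wh\Gamma$ give $\Gamma^F_{ij}(\wh E)=\gamma_F\delta_{ij}+O_\prec(\psi)$.

Proposition \ref{pro:flow} with $W=F$ and $W=F^T$, together with $\|\wh y-y\|=O(\alpha)$ and Assumption \ref{a:inc} $(ii)$, gives \eqref{eq:flat} at $\wh E$. Since $\|G(\wh E)\|\lesssim N$ with high probability, both estimates hold at $z_0$ as well.

Let $J=x(z)-x(z_0)$, so that $\|J\|\lesssim\alpha^2$. The resolvent identity gives
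\[
\Gamma^F(z)-\Gamma^F(z_0)=\Gamma^F(z_0)\big(J+J\Gamma(z)J\big)\Gamma(z_0).
\]
The middle factor has norm $O(\alpha^4N^{2/3})$. The rows and columns of the outer factors have squared norm $O_\prec(N\psi^2)=O_\prec(1/\alpha)$. As $\alpha^3N^{2/3}=N^{3\eps}\Psi$, Lemma \ref{lem:schur} gives \eqref{eq:multiplier}, and hence \eqref{eq:flat} on $\cD$. The same factorization gives $\Gamma^F_{ij}(z)\prec N^{3\eps}\Psi$. The left side does not depend on $\eps$, so $\Gamma^F_{ij}(z)\prec\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:green}]
With high probability $\lambda_1>\wh E\ge E_--CN^{-2/3+2\eps}$, and $\eps$ is arbitrarily small. The bound on $G(z)$ follows from \eqref{eq:GGamma} and \eqref{eq:entries}.
\end{proof}

\section{Integration by parts and the Wick rule}\label{s:wick}

An \emph{observable of order $d$} is an expression $P=\sum_Mc_MM$ with the following properties. The $M$ are monomials of bounded degree in the entries $\Gamma^F_{ij}(\zeta)$, where $F\in\{y,\wt y\}$ and $\zeta$ ranges over boundedly many points of $\cD\cup\{z_0\}$. The coefficients are deterministic and satisfy $\sum_M|c_M|\Psi^{\deg M}\prec\Psi^d$. Define derivations on observables by
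\[
\partial_k\Gamma^F_{ij}(\zeta)=\Gamma^F_{ik}(\zeta)\Gamma_{kj}(\zeta),\qquad \bar\partial=\frac1N\sum_l\partial_l .
\]
They raise the order by one.

We write $\tO(Y)$ for $O_\prec(N^{C\eps}Y)$, where $C$ depends only on the degrees involved. An observable of order $d$ is $\tO(\Psi^d)$, and it is $O_\prec(\Psi^d)$ if $z_0$ does not occur. All observables are deterministically bounded by a power of $N$, so such estimates may be used inside expectations.

\begin{lem}[Integration by parts]\label{lem:ibp}
Let $P$ have order $d$, and let $b,b^1,\dots,b^p$ be bounded deterministic functions of $A$, with diagonal entries $b_k,b^j_k$. For distinct $k_1,\dots,k_p$,
\begin{equation}\label{eq:decouple}
\E\big[b^1_{k_1}\cdots b^p_{k_p}P\big]=\tr b^1\cdots\tr b^p\;\E P+\tO(\Psi^{d+1}).
\end{equation}
If $\tr b=0$, then
\begin{equation}\label{eq:ibp}
\E[b_kP]=\tr(bx)\,\E[(\partial_k-\bar\partial)P]+\tO(\Psi^{d+2}).
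\end{equation}
\end{lem}

\begin{proof}
Let $P^{kl}$ be the value of $P$ after exchanging the $k$-th and $l$-th diagonal entries of $A$. The exchange preserves the law of $A$, so \eqref{eq:entries} holds before and after it. It changes $x(\zeta)$ only at $k$ and $l$, by $\pm(x_l-x_k)+\tO(\Psi^2)$. Two applications of the resolvent identity give
\[
P^{kl}-P=(x_l-x_k)(\partial_k-\partial_l)P+\tO(\Psi^{d+2})=\tO(\Psi^{d+1}).
\]
Exchange $k_1$ with $l$ and average over $l$. This replaces $b^1_{k_1}$ by $\tr b^1$ with an error $\tO(\Psi^{d+1})$; the terms $l\in\{k_2,\dots,k_p\}$ contribute only $\tO(\Psi^d/N)$. Iterating gives \eqref{eq:decouple}. If $\tr b=0$, then
\[
\E[b_kP]=\frac1N\sum_l\E\big[b_l(P^{kl}-P)\big]=\frac1N\sum_l\E\big[b_l(x_l-x_k)(\partial_k-\partial_l)P\big]+\tO(\Psi^{d+2}).
\]
Applying \eqref{eq:decouple} to the right side gives \eqref{eq:ibp}.
\end{proof}

Abbreviate $\Gamma=\Gamma(z)$ and $\Gamma'=\Gamma(z')$. For two matrices set
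\[
\langle X,Y\rangle=\frac1{N^2}\Tr XY,\qquad \Cov(X,Y)=\frac1N\sum_iX_{ii}Y_{ii}-\tr X\tr Y .
\]

\begin{lem}\label{lem:contract}
Let $z,z'\in\cD\cup\{z_0\}$ and let $\Phi$ have order $0$. Then
\begin{align}
\E[(\tr\Gamma^F)\Phi]&=\tau_F\,\E[(\tr\Gamma)\Phi]+\tO(N^{-\fc}\Psi),\label{eq:C1}\\
\E[\langle\Gamma^F,\Gamma'\rangle\Phi]&=\tau_F\,\E[\langle\Gamma,\Gamma'\rangle\Phi]+\tO(N^{-\fc}\Psi^2).\label{eq:C2}
\end{align}
If $\beta=2$, then also $\E[\langle\Gamma,(\Gamma')^T\rangle\Phi]=\tO(N^{-\fc}\Psi^2)$.
\end{lem}

\begin{proof}
We have $\sum_k|F_{ik}|\lesssim N^{1/2}$ and $N^{1/2}\Psi^2\le N^{-\fc}$. Also $x_k(z)=x_k+\tO(\Psi^2)$. So for observables $P_{ki}$ of order $d$, \eqref{eq:ibp} gives
\begin{equation}\label{eq:master}
\frac1N\sum_{i,k}F_{ik}\E[x_k(z)P_{ki}]=\frac1N\sum_{i,k}F_{ik}\E[(\partial_k-\bar\partial)P_{ki}]+\tO(N^{-\fc}\Psi^d).
\end{equation}
We combine this with $\Gamma^F=F+Fx(z)\Gamma$ and $\|\Gamma\|_{\rm HS}=\tO(N\Psi)$.

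For \eqref{eq:C1}, recall that $\tr F=0$ and take $P_{ki}=\Gamma_{ki}\Phi$. Then
\[
(\partial_k-\bar\partial)P_{ki}=\Gamma_{ki}\big(\Gamma_{kk}\Phi+(\partial_k-\bar\partial)\Phi\big)-N^{-1}(\Gamma^2)_{ki}\Phi .
\]
By \eqref{eq:flat} we may replace $F_{ik}\Gamma_{ki}$ by $\tau_F/N$. The average of $(\partial_k-\bar\partial)\Phi$ over $k$ vanishes. The last term contributes $-N^{-2}\Tr(F\Gamma^2)\Phi=\tO(\Psi^2)$.

For \eqref{eq:C2}, note that $\langle F,\Gamma'\rangle=\tO(N^{-1/2}\Psi)$ is negligible, and take $P_{ki}=N^{-1}(\Gamma\Gamma')_{ki}\Phi$. We have
\[
\partial_k(\Gamma\Gamma')_{ki}=(\Gamma\Gamma')_{kk}\Gamma'_{ki}+\Gamma_{kk}(\Gamma\Gamma')_{ki}.
\]
The first summand gives the main term, by \eqref{eq:flat}. The second summand and the derivatives of $\Phi$ give terms $N^{-2}\Tr(FJ\Gamma\Gamma')$ with diagonal $J=\tO(\Psi)$. The derivative $\bar\partial(\Gamma\Gamma')$ gives $-N^{-3}\Tr(F\Gamma(\Gamma+\Gamma')\Gamma')\Phi$. All of these are $\tO(\Psi^3)$.

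Finally, replace $\Gamma'$ by $(\Gamma')^T$ and take $F=y$. The main summand becomes $(\Gamma(\Gamma')^T)_{kk}\Gamma'_{ik}$, and the others are bounded as before. Hence
\[
(1-\sigma_y)\,\E[\langle\Gamma,(\Gamma')^T\rangle\Phi]=\tO(N^{-\fc}\Psi^2).
\]
Since $B-B^T=R^{-1}(R^T-R)(R^T)^{-1}$, for $\beta=2$ we have $2(1-\sigma_y)=\tr(y-y^T)^2\gtrsim\tr(B-B^T)^2\gtrsim1$.
\end{proof}

\begin{pro}[Wick rule]\label{pro:wick}
Let $z,z'\in\cD$, and let $\Phi$ be an observable of order $0$ in which $z_0$ does not occur. Then, for some $c>0$ depending only on $\fc$ and the degree of $\Phi$,
\begin{equation}\label{eq:wick}
\E[\Cov(\Gamma^F,\Gamma')\Phi]=\frac2\beta\,\tau_F\,\E[\langle\Gamma,\Gamma'\rangle\Phi]+O(N^{-c}\Psi^2).
\end{equation}
\end{pro}

\begin{proof}
Put $\Gamma^0=\Gamma(z_0)$, $X=\Gamma-\Gamma^0$, $X'=\Gamma'-\Gamma^0$ and $X^F=\Gamma^F(z)-\Gamma^F(z_0)$. Apply \eqref{eq:master} at $z$ and at $z_0$ and subtract. This gives
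\[
\frac1N\sum_i\E[X^F_{ii}X'_{ii}\Phi]=\frac1N\sum_{i,k}F_{ik}\,\E\big[(\partial_k-\bar\partial)(X_{ki}X'_{ii}\Phi)\big]+\tO(N^{-\fc}\Psi^2).
\]
We evaluate the terms on the right up to errors $\tO(N^{-\fc}\Psi^2)$.

First, $\partial_kX_{ki}=\Gamma_{kk}\Gamma_{ki}-\Gamma^0_{kk}\Gamma^0_{ki}$. By \eqref{eq:flat}, it contributes $\tau_F\tr X\tr X'\,\Phi$.

Second, $\partial_kX'_{ii}=X'_{ik}\Gamma'_{ki}+\Gamma^0_{ik}X'_{ki}$. It contributes $\Phi$ times
\[
\frac1N\sum_{i,k}\Big[\big(F\circ(\Gamma')^T\big)\circ X^T\circ X'+\big(F\circ\Gamma^0\big)\circ X^T\circ(X')^T\Big]_{ik}.
\]
By \eqref{eq:flat} and two applications of \eqref{eq:multiplier}, we may replace the two inner products by $\tau_F\Pi$ and $\sigma_F\Pi$, at a cost $\tO(N^{-\fc}\Psi^2)$ in operator norm. The result is $\tau_F\langle X,X'\rangle+\sigma_F\langle X,(X')^T\rangle$. For $\beta=1$ the two summands are equal. For $\beta=2$ the second one is negligible in expectation, by Lemma \ref{lem:contract}.

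Third, $\bar\partial X_{ki}$ gives terms $N^{-2}\Tr(JF\Gamma(\zeta)^2)$ with $\zeta\in\{z,z_0\}$ and diagonal $J=\tO(\Psi)$. These are $\tO(\Psi^3)$. In all remaining terms $X_{ki}$ is not differentiated. They have the form $N^{-1}\sum_{i,k}(F\circ X^T)_{ik}u_iv_k$ with $\|u\|_\infty\|v\|_\infty=\tO(\Psi^2)$, and are $\tO(\Psi^3)$ by \eqref{eq:multiplier}.

Now subtract \eqref{eq:C1}, used with the observable $\Psi^{-1}(\tr X')\Phi$. We obtain
\[
\E[\Cov(X^F,X')\Phi]=\frac2\beta\,\tau_F\,\E[\langle X,X'\rangle\Phi]+\tO(N^{-\fc}\Psi^2).
\]
The covariance is unchanged when a multiple of the identity is added to either argument. The diagonal entries contribute only $\tO(\Psi^2/N)$ to $\langle\cdot,\cdot\rangle$. Hence \eqref{eq:entries} shows that
\[
|\Cov(X^F,X')-\Cov(\Gamma^F,\Gamma')|+|\langle X,X'\rangle-\langle\Gamma,\Gamma'\rangle|\prec N^{-\eps/2}\Psi^2 .
\]
Since $\Phi\prec1$, the total error is $O_\prec((N^{C\eps-\fc}+N^{-\eps/2})\Psi^2)$. Choose $\eps$ so that $C\eps\le\fc/2$.
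\end{proof}

\section{Loop equations and edge universality}\label{s:loop}

Let $\mathsf w_i=(E_--\lambda_i)/\varsigma$, and define
\[
s(w)=\sum_{i=1}^N\frac1{\mathsf w_i-w}+N\varsigma m=-\varsigma\big(\Tr G(z)-Nm\big),\qquad z=E_--\varsigma w .
\]
Let $\Phi=\Phi(s(w_1),\dots,s(w_p))$ be a polynomial, with partial derivatives $\Phi_j$. Put
\[
\mathcal L_w(s,\Phi)=\Big(s(w)^2-w+\Big(\frac2\beta-1\Big)\partial_ws(w)\Big)\Phi+\frac2\beta\sum_{j=1}^p\Phi_j\,\partial_{w_j}\frac{s(w)-s(w_j)}{w-w_j}.
\]
Difference quotients are extended analytically to the diagonal. We use the following special case of the edge convergence criterion in \cite[Section 1.1]{BH}.

\begin{thm}[Bourgade--Huang]\label{thm:BH}
Let $\beta\in\{1,2\}$. For each $N$, let $s$ be the Stieltjes transform of a random configuration of $N$ real points, plus a real constant. Suppose that $\E\mathcal L_w(s,\prod_{j=1}^ps(w_j))\to0$ for every $p\ge0$, uniformly for $w,w_1,\dots,w_p$ in compact subsets of $\mathbb C\setminus\mathbb R$. Then the configurations converge in distribution, in the vague topology, to the Airy$_\beta$ point process.
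\end{thm}

\begin{pro}\label{pro:loop}
Let $\Phi$ be a polynomial in a fixed number of variables, of bounded degree, with deterministic coefficients that are $O_\prec(1)$. Then $\E\mathcal L_w(s,\Phi)=O(N^{-c})$, uniformly for $w,w_1,\dots,w_p$ of modulus at most $M_N$ and at distance at least $\eta_0$ from $\mathbb R$.
\end{pro}

\begin{proof}
Since $\eta_0$ and $M_N$ are arbitrary, uniform estimates on analytic functions of $w,w_1,\dots,w_p$ extend to their derivatives and difference quotients by Cauchy's formula. Let
\[
\mathsf q=N\kappa_1\varsigma=(N\kappa_2)^{1/3}\sim\Psi^{-1},\qquad \wt s(w)=-\mathsf q\tr\Gamma(z).
\]
By \eqref{eq:GGamma} and \eqref{eq:entries}, $s(w)=-N\varsigma\tr(\dot x\Gamma(z))+O_\prec(\Psi)$. By \eqref{eq:decouple} and $\tr\dot x=\kappa_1$, all joint moments of $s$ and of $\wt s$ agree up to $\tO(\Psi)$. It therefore suffices to prove the claim for $\wt s$. Then $\Phi$ is an observable of order $0$.

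Write $X\simeq Y$ if $\E X=\E Y+O(N^{-c}\Psi^2)$, and let $z_j=E_--\varsigma w_j$. We have
\[
\tr x(z)=\kappa_1(z-E_-)+O_\prec(\Psi^4),\qquad \kappa_1(z-E_-)=-\kappa_2\mathsf q^{-2}w .
\]
In the other two terms of \eqref{eq:star} we may replace $x(z)$ by $x$, with an error $O_\prec(\Psi^3)$. Multiply \eqref{eq:star} by $\Phi$, and apply \eqref{eq:ibp} with $b=x^2-1$ and with $b=x$. This gives
\begin{equation}\label{eq:pre}
\kappa_2\mathsf q^{-2}w\,\Phi\simeq(\tr x^3)\,\mathcal I_y+\mathcal I_{\wt y},\qquad \mathcal I_F:=\frac1N\sum_k(\partial_k-\bar\partial)(\Gamma^F_{kk}\Phi).
\end{equation}
Since $\partial_k\wt s(w_j)=-\mathsf qN^{-1}(\Gamma(z_j)^2)_{kk}$, we have exactly
\begin{equation}\label{eq:IF}
\mathcal I_F=\big(\tr\Gamma^F\tr\Gamma+\Cov(\Gamma^F,\Gamma)-\langle\Gamma^F,\Gamma\rangle\big)\Phi-\frac{\mathsf q}N\sum_j\Phi_j\Cov\big(\Gamma^F,\Gamma(z_j)^2\big).
\end{equation}

The resolvent identity gives
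\[
\frac{\Gamma(z)-\Gamma(z')}{z-z'}=\Gamma(z)\big(\dot x+O_\prec(\Psi^2)\big)\Gamma(z'),
\]
with a diagonal error. By \eqref{eq:decouple}, we may replace $\dot x$ by $\kappa_1$ inside expectations. Thus, for every observable $\Xi$ of order $0$ and $z'=E_--\varsigma w'$,
\begin{align*}
\langle\Gamma(z),\Gamma(z')\rangle\,\Xi&\simeq\mathsf q^{-2}\,\frac{\wt s(w)-\wt s(w')}{w-w'}\,\Xi,\\
-\frac{\mathsf q}N\Cov\big(\Gamma^F(z),\Gamma(z')^2\big)\,\Xi&\simeq\Xi\;\partial_{w'}\Cov\big(\Gamma^F(z),\Gamma(z')\big).
\end{align*}
Insert these relations, \eqref{eq:C1}, \eqref{eq:C2} and \eqref{eq:wick} into \eqref{eq:IF}. For the last term we differentiate \eqref{eq:wick} in $w'$, keeping the test observable fixed. We find
\[
\mathcal I_F\simeq\tau_F\,\mathsf q^{-2}\big(\mathcal L_w(\wt s,\Phi)+w\Phi\big).
\]
Since $(\tr x^3)\tau_y+\tau_{\wt y}=\kappa_2$, relation \eqref{eq:pre} becomes $\kappa_2\mathsf q^{-2}\mathcal L_w(\wt s,\Phi)\simeq0$. This is the claim.
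\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:BH} and Proposition \ref{pro:loop}, the points $\mathsf w_i$ converge vaguely to the Airy$_\beta$ process. It remains to show that no point escapes to $+\infty$, i.e.
\begin{equation}\label{eq:tight}
\lim_{u\to\infty}\limsup_{N\to\infty}\mathbb P(\mathsf w_1\ge u)=0 .
\end{equation}
By Theorem \ref{thm:green} and a diagonal argument, there is a sequence $M_N\prec1$ with $\mathbb P(\mathsf w_1\ge M_N-1)\to0$.

Let $w=u+\ii$ with $4\le u\le M_N-1$, and put $P=s(w)^2-w$. The larger of the numbers $|s(w)\pm\sqrt w|$ is at least $\sqrt u$, so the smaller is at most $|P|/\sqrt u$. Therefore
\begin{equation}\label{eq:ims}
\im s(w)\le\frac{1+|P|}{\sqrt u},\qquad |s(w)|\im s(w)\lesssim(1+|P|)^{3/2}.
\end{equation}
Since $\im w=1$, we have $|\partial_ws(w)|\le\im s(w)$. For $w_j\in\{w,\bar w\}$ we also have
\[
\Big|\partial_{w_j}\frac{s(w)-s(w_j)}{w-w_j}\Big|\le\sum_i|\mathsf w_i-w|^{-3}\le\im s(w).
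\]
Apply Proposition \ref{pro:loop} to $\Phi=P\overline P^{\,2}$, which is a polynomial in $s(w)$ and $s(\bar w)$. With \eqref{eq:ims}, this yields
\[
\E|P|^4\le\tfrac12\E\big[(1+|P|)|P|^3\big]+C\,\E(1+|P|)^{7/2}+o(1).
\]
Hence $\E|P|^4\lesssim1$ and $\E(\im s(w))^4\lesssim u^{-2}$, uniformly in $u$. A point $\mathsf w_i\in[u,u+1]$ forces $\im s(w)\ge1/2$, so such a point exists with probability $O(u^{-2})$. Summing over unit intervals proves \eqref{eq:tight}. Vague convergence and \eqref{eq:tight} imply \eqref{eq:main}.
\end{proof}

\section{Proofs of the corollaries}\label{s:appl}

\begin{proof}[Proof of Corollary \ref{cor:haar}]
We show that Assumption \ref{a:inc} holds with high probability, after decreasing $\fc$. The corollary then follows from the Borel--Cantelli lemma. By Lipschitz continuity and a union bound it is enough to fix $\omega,\omega'$. We use two standard concentration inequalities \cite{Led}. An $l$-Lipschitz function on $SU(N)$ or $SO(N)$, in the Hilbert--Schmidt metric, deviates from its mean by $u$ with probability at most $C\exp(-cNu^2/l^2)$. A function of a uniform permutation that changes by $O(1/N)$ under transpositions satisfies the same bound with $l=1$.

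$(a)$ Since $B_0$ is diagonal, restricting to $\det V=1$ does not change the law of $B$. The entries of $X$ and $Y$ are centered and Lipschitz in $V$, hence $O_\prec(N^{-1/2})$. This gives $(i)$.

By permutation invariance, $\E[X\circ Y]=a\Pi+O_\prec(1/N)$ in norm, for some scalar $a$. Let $Z=X\circ Y-\E[X\circ Y]$, whose entries are $O_\prec(1/N)$. With high probability, if $\|Z\|\ge N^{-1/5}$, then its top singular vectors lie in the set $\mathcal V$ of unit vectors with entries at most $N^{-0.29}$ in modulus. For $f,h\in\mathcal V$, the function
\[
f^*(X\circ Y)h=\Tr\big(\diag(\bar f)X\diag(h)Y^T\big)
\]
is $CN^{-0.29}$-Lipschitz in $V$. So $|f^*Zh|\ge N^{-1/5}/2$ has probability at most $C\exp(-cN^{1.18})$. A union bound over a $\frac14$-net of $\mathcal V$, of cardinality $\mathrm e^{CN}$, gives $\|Z\|\le N^{-1/5}$ with high probability. Testing against the constant vector shows that $a=\tr XY^T+O(N^{-1/5})$, and $(ii)$ follows.

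In the unitary case $\E y_{ij}^2=0$ for $i\ne j$. Concentration then gives $\tr yy^T\prec N^{-1/2}$. Hence $\tr(B-B^T)^2\gtrsim\tr(y-y^T)^2\ge1$ with high probability, which is $(iii)$.

$(b)$ The matrices $R^\circ(\omega)$ and $R^\circ(\omega')$ are circulant. Their symbols $f$ and $h$ on $\mathbb Z/N\mathbb Z$ are bounded, have mean zero, and are permuted by the same uniform permutation. The entries $N^{-1}\sum_jf_j\mathrm e^{2\pi\ii jl/N}$ are centered, hence $O_\prec(N^{-1/2})$.

The matrix $X\circ Y$ is circulant as well. Its eigenvalues are $N^{-1}\sum_jf_jh_{l-j}$ or $N^{-1}\sum_jf_jh_{j-l}$, according to the choice of $Y$, and $l=0$ corresponds to the constant vector. Except for the second expression at $l=0$, each has mean $O(1/N)$ and is therefore $O_\prec(N^{-1/2})$. This gives $(ii)$. It also gives $\tr yy^T\prec N^{-1/2}$, and hence $(iii)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:etf}]
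Let $P$ be the coordinate projection onto the chosen subset, and take $A=-P$, $B=-Q$. Each $R^\circ(\omega)$ is a scalar multiple of $Q-q$, so Assumption \ref{a:inc} holds with $\beta=1$. Put
\[
\varphi=\frac\pi4+\frac{\mathsf b-\mathsf a}2,\quad \nu=\tan\varphi,\quad m=\frac{\sin2\varphi}{\cos(\mathsf a+\mathsf b)},\quad x=\frac{P-p}{\sqrt{p(1-p)}},\quad y=\frac{Q-q}{\sqrt{q(1-q)}} .
\]
The matrices $g=m(1+\nu x)$ and $R=m(1+y/\nu)$ are bounded above and below by positive constants, because $\mathsf a+\mathsf b\le\pi/2-c'$. With $\mathsf s=\pi/4+(\mathsf a+\mathsf b)/2$, a direct computation gives $g^{-1}=A-\omega_B$ and $R^{-1}=B-\omega_A$, where
\[
\omega_B=-\sin^2\mathsf s-\sin\mathsf s\cos\mathsf s\cot\varphi,\qquad \omega_A=-\sin^2\mathsf s-\sin\mathsf s\cos\mathsf s\tan\varphi .
\]
So Assumption \ref{a:edge} holds, and
\[
E_-=-1-\sin(\mathsf a+\mathsf b),\qquad \kappa_1=\frac2{\cos(\mathsf a+\mathsf b)},\qquad \kappa_2=\frac{2\sin(2\mathsf a+2\mathsf b)}{\sin2\mathsf a\,\sin2\mathsf b}.
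\]
The eigenvalues of $P+Q$ that exceed $1$ are the numbers $1+\sqrt{\ell_j}$ with $\ell_j>0$. Theorem \ref{thm:main} thus gives the claim with center $\sin^2(\mathsf a+\mathsf b)$ and scale $2\varsigma\sin(\mathsf a+\mathsf b)$, which is the stated scale.
\end{proof}

\appendix
\section{Auxiliary inequalities}

\begin{lem}[Matrix Freedman inequality \cite{Tro}]\label{lem:freedman}
Let $\Delta_\ell$ be a finite sequence of martingale differences, scalar or $N\times N$, with $\|\Delta_\ell\|\le b$. Suppose that the sum of the conditional expectations of $\Delta_\ell\Delta_\ell^*$, and that of $\Delta_\ell^*\Delta_\ell$, have norm at most $v$. Then
\[
\mathbb P\Big(\Big\|\sum_\ell\Delta_\ell\Big\|\ge u\Big)\le2N\exp\Big(-\frac{u^2}{2v+2bu/3}\Big).
\]
In particular $\|\sum_\ell\Delta_\ell\|\prec b+\sqrt v$.
\end{lem}

\begin{lem}\label{lem:gronwall}
Let $u_n\ge0$ and $0\le\gamma_n\le1$. Suppose that $u_n\le a/n+\sum_{\ell=n+1}^N(1+\gamma_\ell)u_\ell/(\ell-1)$ for $1\le n_0\le n\le N$. Then, in the same range,
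\[
u_n\le\frac an(1+2\log N)\exp\Big(\sum_{\ell=n+1}^N\frac{\gamma_\ell}\ell\Big).
\]
\end{lem}

\begin{proof}
The sum $\Sigma_n$ in the hypothesis satisfies $\Sigma_N=0$ and $(n-1)\Sigma_{n-1}\le(1+\gamma_n/n)\,n\Sigma_n+2a/n$. Iterate this inequality.
\end{proof}

\begin{lem}[Schur]\label{lem:schur}
If $Y_{ij}=\sum_lu_{il}v_{lj}$, then $\|W\circ Y\|\le\|W\|\max_i\|u_{i\cdot}\|\max_j\|v_{\cdot j}\|$. In particular $\|W\circ Y\|\le\|W\|\|Y\|$.
\end{lem}

\begin{proof}
We have $|f^*(W\circ Y)h|\le\|W\|\sum_l\|(f_iu_{il})_i\|\,\|(v_{lj}h_j)_j\|$. Apply the Cauchy--Schwarz inequality in $l$.
\end{proof}

\end{document}
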